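\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\B{\mathbb{B}}
\def\CP{\mathbb{CP}}
\def\PP{\mathbf{P}}
\def\D{\mathcal{D}}
\def\J{\mathcal{J}}
\def\dbar{\bar{\partial}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]

\title[Negatively curved complete intersections]{Towers of branched covers
and negatively curved complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that a projective manifold of dimension $n\ge 2d$ contains
$d$-dimensional complete intersections carrying K\"ahler metrics whose Calabi
curvature operator is negative definite. In particular their holomorphic
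bisectional curvature is negative, a property previously obtained by Mohsen
for $n\ge 4d-1$. The bound $n\ge 2d$ is optimal for $\CP^n$. The submanifolds
are deformations of subvarieties of towers of double covers, chosen by an
estimated transversality argument.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a connected compact K\"ahler manifold of complex dimension
$n$, and let $L$ be an ample line bundle on $M$. By a complete intersection of
dimension $d$ we always mean the common zero set of $c=n-d$ sections of powers
of $L$ whose differentials are independent along it. Complete intersections of
large degree tend to be negatively curved, and more so as the codimension
grows. We ask how large $c$ must be for some of them to carry a K\"ahler metric
of negative holomorphic bisectional curvature.

Such a metric makes the cotangent bundle ample, and for ampleness the answer is
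known. Schneider \cite{Sch} proved that a $d$-dimensional submanifold of
$\CP^n$ has no symmetric differentials when $n<2d$. In the opposite direction,
Debarre \cite{De} conjectured that general complete intersections of large
degree have ample cotangent bundle when $n\ge 2d$. This was proved by Xie
\cite{Xie} and by Brotbek and Darondeau \cite{BD}. These theorems do not provide
metrics of negative bisectional curvature. Indeed, it is now known that an ample
vector bundle need not carry any Griffiths positive Hermitian metric
(\cite{DX}, \cite{OA}).

The metric question was first solved in large codimension by Mohsen \cite{Mo}.
Using the transversality theory of Donaldson and Auroux, he constructed for
$n\ge 4d-1$ complete intersections on which the metric induced by $\omega$ has
negative bisectional curvature. These were the first compact simply connected
examples in dimension $d\ge 2$. Ancona and Gayet \cite{AG} later showed that,
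for $n\ge 3d-1$, the induced metric on a random complete intersection has
negative bisectional curvature on most of its volume.
\medskip

We prove that the algebraic bound is also the metric one: {\em whenever
$n\ge 2d$, there are $d$-dimensional complete intersections in $M$ with K\"ahler
metrics of negative bisectional curvature} (Theorem \ref{main}). For instance,
such surfaces exist in $\CP^4$, whereas \cite{Mo} requires $\CP^7$. Our metrics
have a stronger property: their curvature is negative definite on the whole
symmetric square of the tangent bundle. For a metric induced from $\CP^n$ this
would require $c\ge d(d+1)/2$.
\medskip

Our transversality step adapts an idea from Auroux's work \cite{A1} on maps to projective spaces,
which builds on \cite{Do}. There a manifold is described by a succession of
pencils and branched covers defined by sections of $L^{\otimes k}$. These maps
are examined at the scale $k^{-1/2}$, and they are made generic by keeping their
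jets at an estimated distance from certain strata (see also \cite{A2}). We use
similar objects to produce curvature.

We start from finitely many pencils on $M$, and for each of them we take a
double cover of $M$ branched near many fibers, spaced at distance about
$k^{-1/2}$. The branching allows us to write down a K\"ahler potential which adds
as much negative curvature as we like in the direction transverse to the fibers.
The potential has to be cut off, and this creates errors. They are negligible
except very close to the ramification divisor. There they cannot be avoided on
the cover itself, because the normal bundle of that divisor is positive.

We therefore pass to a $d$-dimensional subvariety $X$ of the fiber product of
the covers. The errors can be absorbed on $X$ if the projection $X\to M$ kills
no differential operator of order exactly two, in a quantitative sense. The jets
which violate this condition form a stratum that can be avoided when $n\ge 2d$.
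Finally, if the degrees of the successive covers double, then $X$ deforms to a
complete intersection in $M$.

Several other ideas are borrowed. That branching creates negative curvature is
the principle behind the examples of Mostow and Siu \cite{MS} and of Zheng
\cite{Zh}. The use of rapidly oscillating functions with a slowly varying
cut-off goes back to Nash \cite{Na}. Degenerations of hypersurfaces to cyclic
covers are classical; see Mori \cite{Mori}. Our way of composing fixed equations
with maps of large degree is reminiscent of the Fermat type equations of
\cite{BD} and \cite{Xie}.
\medskip

Section 2 states the result and rewrites the curvature condition as a linear
inequality on potentials. Section 3 constructs the towers and proves the
transversality estimate, and Section 4 constructs the potentials. In Section 5
we assemble the metric and carry it over to a complete intersection.

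\section{Negative curvature as a linear inequality}

We write $R_{i\bar jk\bar l}$ for the curvature tensor of a K\"ahler metric,
with the sign for which $\CP^n$ is positively curved. The following form was
introduced by Calabi and Vesentini \cite{CV}.

\begin{defn}
A K\"ahler metric on $X$ has {\em negative Calabi operator} if
$$\sum R_{i\bar jk\bar l}\,a^{ik}\,\overline{a^{jl}}<0$$
for every nonzero symmetric tensor $a\in S^2TX$.
\end{defn}

When $a$ is the symmetric product of two vectors $v$ and $w$, this sum is
$R(v,\bar v,w,\bar w)$. So a metric with negative Calabi operator has negative
holomorphic bisectional curvature. Our main result is the following.

\begin{thm}\label{main}
Let $1\le d\le n/2$ and $c=n-d$. There is an integer $m\ge 1$, depending only on
$(M,L)$, such that for every sufficiently large $k$ there exist a smooth real
function $\varphi$ on $M$ and a nonempty subset
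$\mathcal{U}\subset H^0(M,L^{\otimes mk})^{\oplus c}$, open in the usual
topology, with the following property. Every element of $\mathcal{U}$ defines a
complete intersection $X$ of dimension $d$, and
$(\omega+i\partial\dbar\varphi)_{|X}$ is a K\"ahler form with negative Calabi
operator.
\end{thm}

The proof occupies the rest of the paper. We first set up a language in which
the conclusion is linear in $\varphi$.

For a point $z$ of a complex manifold $Y$, let $\D_zY$ be the space of
functionals
$$D=\sum a^{il}\,\partial_i\partial_l+\sum\xi^i\,\partial_i\qquad(a^{il}=a^{li}),$$
where $\partial_i=\partial/\partial z_i$ in holomorphic coordinates and all
derivatives are evaluated at $z$. This space is the dual of
$\mathfrak{m}_z/\mathfrak{m}_z^3$, so it does not depend on the coordinates.
Neither does the {\em symbol} $a\in S^2T_zY$. A holomorphic map $f$ acts by
$(f_*D)g=D(g\circ f)$. If a submanifold $X\subset Y$ is cut out transversely by
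some equations, then $\D_zX$ is the subspace of those $D\in\D_zY$ such that
\begin{equation}\label{tangent}
DG=0\quad\text{and}\quad a(dG,\cdot)=0\qquad\text{for each equation }G.
\end{equation}

For a smooth real function $\phi$ we set
$$B_\phi(D)=D\overline{D}\phi.$$
This is a Hermitian form on $\D_zY$, and it vanishes when $\phi$ is
pluriharmonic. Hence $B_\alpha$ is defined for every closed real $(1,1)$-form
$\alpha$, by writing locally $\alpha=i\partial\dbar\phi$. It is linear in
$\alpha$, and $B_{f^*\alpha}(D)=B_\alpha(f_*D)$.

\begin{lem}\label{crit}
The form $\alpha$ is K\"ahler with negative Calabi operator if and only if
$B_\alpha$ is positive definite at every point.
\end{lem}

\begin{proof}
On operators with zero symbol, $B_\alpha$ is the Hermitian form defined by
$\alpha$. So we may assume that $\alpha$ is K\"ahler. In normal coordinates at
$z$ we then have
$B_\alpha(D)=|\xi|^2-\sum R_{i\bar jk\bar l}\,a^{ik}\overline{a^{jl}}$.
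\end{proof}

We fix a Hermitian norm $|\cdot|$ on the bundle $\D M$. The next lemma will be
used to control all cut-offs near the branch divisors.

\begin{lem}\label{product}
Let $\pi:Y\to M$ be holomorphic, let $\chi$ be a smooth real function on $M$,
and let $f$ be holomorphic near $z\in Y$. For $D\in\D_zY$ with symbol $a$, put
$D'=2a(df,\cdot)+f(z)D\in\D_zY$. Then
\begin{equation}\label{leibniz}
B_{\chi|f|^2}(D)=\chi\,|Df|^2+2\,\mathrm{Re}\bigl(\overline{Df}\cdot
(\pi_*D')\chi\bigr)+B_\chi(\pi_*D').
\end{equation}
If $\chi=\rho^4$ with $\rho\ge 0$ smooth, then
$B_{\chi|f|^2}(D)\ge -C|\pi_*D'|^2$, where $C$ depends only on $\rho$.
\end{lem}

\begin{proof}
The Leibniz rule gives $D(fg)=(Df)\,g+D'g$ at $z$, for any smooth $g$.
Holomorphic derivatives do not act on $\bar f$, and antiholomorphic ones do not
act on $f$. Therefore
$D\overline{D}(\chi f\bar f)=(Df+D')(\overline{Df}+\overline{D'})\chi$, which is
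\eqref{leibniz}. If $\chi=\rho^4$, then
$|(\pi_*D')\chi|\le C\rho^2|\pi_*D'|$. So the middle term is at least
$-\rho^4|Df|^2-C^2|\pi_*D'|^2$, and the last assertion follows.
\end{proof}

\section{Towers of double covers}

Replacing $L$ by a power, we assume that its sections embed $M$ in $\CP^q$, with
homogeneous coordinates $x_0,\dots,x_q$. From now on $k$ is a large integer,
and we put
$$\delta=2^{-N},\qquad\text{where}\quad 4^N\le k-2<4^{N+1}.$$
Thus $\delta$ is comparable to $k^{-1/2}$. The letter $C$ denotes positive
constants independent of $k$, which may change from line to line.

\subsection{Pencils at small scale}

Let $\T=\C/(\Z+i\Z)$. Let $p:\T\to\CP^1$ be the Weierstrass function plus a
constant, chosen so that $0$ is not a critical value. Multiplication by $2$ on
$\T$ descends to a rational map of degree $4$, called a Latt\`es map
(see \cite{Mi}). In other words, there are binary quartics $f_0,f_1$ without a
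common root such that
$$p(2w)=f_1(1,p(w))\,/\,f_0(1,p(w)).$$
We scale them so that $\max(|f_0|,|f_1|)\ge\max(|Z_0|,|Z_1|)^4$ at every
$(Z_0,Z_1)\in\C^2$.

If a section $\ell$ of $L$ does not vanish at a point, then every covector at
that point has the form $d(\ell'/\ell)$ for some section $\ell'$. By compactness
we can therefore choose, for $1\le j\le r$, sections $\ell_j,\ell'_j$ of $L$, an
open set $V_j$ relatively compact in $\{\ell_j\ne 0\}$, and a smooth function
$\rho_j\ge 0$ compactly supported in $V_j$, with the following property. At each
point of $M$, the squares of the covectors $d(\ell'_j/\ell_j)$ for which
$\rho_j>0$ span $S^2T^*M$.

We multiply $\ell_j$ by a large constant. Then on $V_j$ we have
$|\ell_j|\ge|\ell'_j|$ and $|\ell_j|\ge|x_i|$ for all $i$, and $\ell'_j/\ell_j$
takes values in a small disc on which $p$ has a holomorphic inverse. So there is
a holomorphic function $u_j$, defined near the closure of $V_j$, such that
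$p(u_j)=\ell'_j/\ell_j$. The covector $du_j$ is a nonzero multiple of
$d(\ell'_j/\ell_j)$.

The quantity $\sum\rho_j^4|a(du_j,du_j)|^2$ vanishes only on operators with zero
symbol, and $B_\omega$ is positive on these. By compactness there is a constant
$A>0$ such that
\begin{equation}\label{base}
B_\omega(D)+A\sum_{j=1}^r\rho_j^4\,|a(du_j,du_j)|^2\ \ge\ C^{-1}|D|^2
\qquad\text{for all }D\in\D M.
\end{equation}
Our aim is to realize the added term as the curvature of a potential. All of the
above data are now fixed.

\begin{lem}\label{maps}
There are constants $q'$ and $C_0\ge 1$ such that, for each $j$ and all large
$k$, there is a morphism $\Sigma_j=(Z_0:\dots:Z_{q'}):M\to\CP^{q'}$, given by
sections of $L^{\otimes(k-1)}$ without a common zero, whose Lipschitz constant is
at most $k^{C_0}$, and such that on $V_j$
$$\max_i|Z_i|=\max(|Z_0|,|Z_1|),\qquad Z_1/Z_0=p(u_j/\delta).$$
\end{lem}

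\begin{proof}
Let $\iota=(\ell_j:\ell'_j:x_0:\dots:x_q):M\to\CP^{q+2}$. Let $\Phi$ be the
endomorphism of $\CP^{q+2}$ which applies $(f_0,f_1)$ to the first two
coordinates and raises the others to the fourth power. Let $\Pi$ be the
endomorphism which raises all coordinates to the power $e=k-1-4^N$. We define
$\Sigma_j$ as the composition of $(\Phi^N\circ\iota,\Pi\circ\iota)$ with the
Segre embedding. We take for $Z_0$ and $Z_1$ the products of $\ell_j^e$ with the
first two coordinates of $\Phi^N\circ\iota$.

The set where the largest coordinate is one of the first two contains
$\iota(V_j)$ and is invariant under $\Phi$. Moreover $\ell_j^e$ is the largest
coordinate of $\Pi\circ\iota$ on $V_j$. This gives the first identity, and the
second follows from the definition of $f_0$ and $f_1$. If $\Lambda$ is a
Lipschitz constant for $\Phi$, then $C(\Lambda^N+e)$ is one for $\Sigma_j$. It
is bounded by a fixed power of $k$.
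\end{proof}

\subsection{The towers and their local charts}

Let $\PP=\CP^q\times(\CP^{q'})^r$, and let $\Psi:M\to\PP$ be given by the
inclusion and by $\Sigma_1,\dots,\Sigma_r$. Let $A_j$ be the line bundle on $\PP$
of degree $1$ on $\CP^q$ and on the $j$-th copy of $\CP^{q'}$, and of degree $0$
on the other factors. Put
$$E_j=A_j^{\otimes 2^j},\qquad H=A_1^{\otimes 2}\otimes E_1\otimes\dots\otimes E_r.$$
These bundles carry their Fubini--Study metrics. Since
$\Psi^*A_j=L^{\otimes k}$, we have
\begin{equation}\label{degrees}
\Psi^*E_j=L^{\otimes 2^jk},\qquad\Psi^*H=L^{\otimes 2^{r+1}k}.
\end{equation}
Let $\pi:E\to M$ be the total space of $\bigoplus\Psi^*E_j$, with tautological
sections $y_1,\dots,y_r$.

Let $\mathcal{P}$ be the space of tuples
$\lambda=(s,t_1,\dots,t_r,F_1,\dots,F_{c-1})$, where $s\in H^0(\PP,E_1)$,
$t_j\in H^0(\PP,E_j^{\otimes 2})$, and
$$F_i=\sum_{I\subset\{1,\dots,r\}}f_{i,I}\prod_{j\in I}y_j,\qquad
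f_{i,I}\in H^0\Bigl(\PP,\,H\otimes\bigotimes_{j\in I}E_j^{-1}\Bigr).$$
It is important that the vector space $\mathcal{P}$ does not depend on $k$. We
fix a Hermitian norm on it.

\begin{defn}
Pulling all coefficients back by $\Psi$, we associate to
$\lambda\in\mathcal{P}$ the compact subvariety
$$X_\lambda=\{s=0,\quad y_j^2=t_j\ \ (1\le j\le r),\quad
F_i=0\ \ (1\le i\le c-1)\}\subset E.$$
We say that $\lambda$ is {\em regular} if the differentials of these $c+r$
equations are independent along $X_\lambda$. In that case $X_\lambda$ is smooth
of dimension $d$.
\end{defn}

For each $j$, choose a binary form $T_j$ of degree $2^{j+1}$ such that
$T_j(1,\cdot)$ has $2^{j+1}$ distinct roots, none of them a critical value of
$p$. Let $\lambda^0\in\mathcal{P}$ be given by $s=0$, $F_i=0$ and
$$t_j=\ell_j^{2^{j+1}}\,T_j(Z_0,Z_1),$$
where $Z_0,Z_1$ are coordinates on the $j$-th copy of $\CP^{q'}$. Over $V_j$ the
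corresponding double cover is branched along a periodic family of level sets of
$u_j$, with period $\delta$. We shall only consider parameters with
$|\lambda-\lambda^0|\le\delta$.
\medskip

Estimates will be made in the following coordinates. Put $\mu=k^{-C_0-1}$, and
let $\B$ be the unit ball of $\C^n$. We take balls of radius $3\mu$ in a fixed
finite atlas of $M$, and we rescale the coordinates by $\mu^{-1}$ so as to
identify each of them with $3\B$. We choose $O(\mu^{-2n})$ such balls, in such a
way that the corresponding copies of $\B$ cover $M$.

The image of one of these balls under $\Psi$ has diameter $O(1/k)$. In each
factor of $\PP$ we pick the homogeneous coordinate which is largest at the
center of the ball. Monomials in these coordinates give holomorphic frames of all
our line bundles, with norms between $C^{-1}$ and $C$. We thus obtain coordinates
$(x,y)\in 3\B\times\C^r$ on $E$, which we call a {\em small chart}.

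The affine coordinates of $\Psi$ are bounded on $3\B$. By Cauchy's estimates, the
functions representing $s$, $t_j$, $f_{i,I}$ and the Hermitian metrics have
derivatives of each order bounded on $2\B$, independently of $k$ and $\lambda$.
In particular there is a constant $R$ such that $|y_j|\le R$ on $X_\lambda$.

We write $\|\cdot\|$ for the Euclidean norm of operators and tensors in a small
chart. An estimate involving $\|\cdot\|$ at a point $z\in E$ is meant to hold in
every small chart whose ball $\B$ contains $\pi(z)$. The two norms on $\D M$ are
related by
\begin{equation}\label{norms}
C^{-1}\mu^2\,\|\pi_*D\|\le|\pi_*D|\le C\,\|\pi_*D\|.
\end{equation}

\subsection{Estimated transversality}

Let $\psi=\sum|y_j|^2$, where the norms are given by the Hermitian metrics. This
is a smooth function on $E$.

\begin{prop}\label{trans}
Assume that $n\ge 2d$. There is a constant $K>0$ such that, for all large $k$,
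there exists a regular parameter $\lambda$ with $|\lambda-\lambda^0|\le\delta$
for which
\begin{equation}\label{vertical}
B_\psi(D)\ \ge\ C^{-1}\|D\|^2-\delta^{-K}|\pi_*D|^2\qquad
\text{for all }D\in\D X_\lambda.
\end{equation}
\end{prop}

We do not claim that $\pi$ immerses $X_\lambda$. When $n=2d$ one expects
isolated singular points. What matters is that an operator killed by $\pi_*$
should have zero symbol. Unlike in \cite{A1}, we can afford to lose any fixed
power of $k$, so a volume count replaces the globalization argument.

We use two standard facts. First, if $\mathcal{S}$ is a complex algebraic subset
of codimension at least $e$ in a complex vector space, then the points of a fixed
ball lying within distance $\gamma\le 1$ of $\mathcal{S}$ fill a volume
$O(\gamma^{2e})$; see \cite{Wo}. Second, if $g_1,g_2$ are continuous
semialgebraic functions on a compact semialgebraic set and $g_2$ vanishes
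wherever $g_1$ does, then $|g_2|^\theta\le C|g_1|$ for some integer
$\theta\ge 1$. This is \L ojasiewicz's inequality \cite[Corollary 2.6.7]{BCR}.

\begin{proof}[Proof of Proposition \ref{trans}]
{\bf Step 1.} We define the stratum to be avoided, and bound its codimension.

Let $\J$ be the vector space of tuples consisting of
\begin{itemize}
\item a point $y\in\C^r$;
\item the $2$-jets at $0$ of functions $s,t_1,\dots,t_r$ of $x\in\C^n$;
\item the $2$-jets at $(0,y)$ of functions $F_1,\dots,F_{c-1}$ on
$\C^n\times\C^r$, subject to $\partial^2F_i/\partial y_j^2=0$ for all $i,j$.
\end{itemize}
Let $\J_0\subset\J$ be the subset where the equations $s$, $y_j^2-t_j$ and $F_i$
vanish at $(0,y)$. It has codimension $c+r$, and $y$ together with the first and
second derivatives are free coordinates on it. We call an operator $D$ at $(0,y)$
{\em tangent} if it satisfies \eqref{tangent} for all these equations.

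Consider the set of elements of $\J_0$ for which either the differentials of the
equations are dependent, or there is a tangent operator with $\pi_*D=0$ and
$a\ne 0$. This set is constructible. Let $\mathcal{S}$ be its closure. We claim
that $\mathcal{S}$ has codimension at least $d+1$ in $\J_0$, hence at least
$n+r+1$ in $\J$.

Fix the set $J=\{j:\ y_j=0\}$. This imposes $|J|$ conditions, so we may assume
that $|J|\le d$, and we must find $d+1-|J|$ more. The covectors $ds$ and $dt_j$
($j\in J$) are dependent in codimension $n-|J|\ge d+1-|J|$, so we may assume that
they are independent. Then the differentials of $s$ and of the $r$ equations
$y_j^2-t_j$ are independent. Their common kernel $W$ has dimension $n-1$. The
vectors of $W$ killed by $\pi_*$ form the space $W_J$ spanned by the
$\partial/\partial y_j$ with $j\in J$.

The restrictions of $dF_1,\dots,dF_{c-1}$ to $W$ are dependent in codimension
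$d+1$. So we may assume that their common kernel $T\subset W$ has dimension $d$.
Next, the condition $\dim(T\cap W_J)\ge 2$ says that a $(c-1)\times|J|$ matrix
has rank at most $|J|-2$. It has codimension $2(c+1-|J|)\ge d+1-|J|$. So we may
also assume that $\dim(T\cap W_J)\le 1$.

Now let $D$ be tangent, with $\pi_*D=0$ and $a\ne 0$. By \eqref{tangent}, $a$
lies in $S^2T$. The kernel of $\pi_*$ on $S^2T$ is $(T\cap W_J)\cdot T$. Hence
$$D=\partial_v\partial_w+\partial_\xi,\qquad 0\ne v\in T\cap W_J,\quad
0\ne w\in T,\quad\pi_*\xi=0.$$
Denote by $v_j,w_j,\xi_j$ the components along $y_j$. The equation
$D(y_j^2-t_j)=0$ reads $v_jw_j+y_j\xi_j=0$. For $j\notin J$ it gives $\xi_j=0$,
so $\xi\in W_J$. For $j\in J$ it gives $v_jw_j=0$.

Let $I\subset J$ be the set of indices with $v_j\ne 0$. For a given $I$, the line
$[v]$ depends on $|I|-1$ parameters. The line $[w]$ lies in the subspace of $W$
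where $w_j=0$ for $j\in I$. This subspace has dimension $n-1-|I|$, so $[w]$
depends on $n-2-|I|$ parameters. The class of $\xi$ in $W_J/\C v$ depends on
$|J|-1$ parameters. The total is $n+|J|-4$.

Each such triple imposes on the jets of the $F_i$ the linear conditions
$$dF_i(v)=0,\qquad dF_i(w)=0,\qquad\partial_v\partial_wF_i+dF_i(\xi)=0.$$
These $3(c-1)$ conditions are independent. Indeed, $v$ and $w$ are linearly
independent, and their symmetric product is a nonzero tensor whose
$(y_j,y_j)$ components all vanish. So the jets for which some triple exists have
codimension at least
\begin{equation}\label{count}
3(c-1)-(n+|J|-4)=2c-d+1-|J|.
\end{equation}
Since $c\ge d$, this is at least $d+1-|J|$, and the claim is proved.
\smallskip

{\bf Step 2.} We choose $\lambda$. In a small chart, taking jets at $(x,y)$
defines a map
$$\mathrm{j}_\lambda:\ 2\B\times\{|y_j|\le 2R\}\longrightarrow\J.$$
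Its values and its first derivatives are bounded independently of $k$, of the
chart, and of $\lambda$ in the ball $|\lambda-\lambda^0|\le\delta$.

Write $\J=\C^r\times\J'$. For fixed $(x,y)$, the $\J'$-component of
$\mathrm{j}_\lambda(x,y)$ is a linear function of $\lambda$. It is surjective,
with a right inverse of norm at most $C\mu^{-2}$. To see this, note that the
bundles in which $s$, $t_j$ and $f_{i,I}$ take values have degree at least $2$ on
$\CP^q$, and nonnegative degree on the other factors of $\PP$. So, in the frames
of the chart, these coefficients can be arbitrary polynomials of degree $2$ in
the affine coordinates of $\CP^q$. Such polynomials generate $2$-jets on $M$ with
uniform bounds, and the rescaling costs a factor $\mu^{-2}$. The derivatives of
$F_i$ involving $y$ are obtained by multiplying them by products of at most two
distinct centered coordinates $y_j$.

Choose $\lambda$ at random, uniformly in the ball of radius $\delta$ around
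$\lambda^0$. By the above, for fixed $(x,y)$ the $\J'$-component of
$\mathrm{j}_\lambda(x,y)$ has a probability density bounded by $k^C$. For
$0<\gamma\le 1/2$, let $\mathrm{vol}(\lambda)$ be the volume of the set of $(x,y)$
such that $\mathrm{j}_\lambda(x,y)$ is within $2\gamma$ of $\mathcal{S}$. By
Fubini's theorem, Step 1 and the bound on tubes, the expectation of
$\mathrm{vol}(\lambda)$ is at most $k^C\gamma^{2(n+r+1)}$.

Suppose that $\mathrm{j}_\lambda$ comes within $\gamma$ of $\mathcal{S}$ at some
point of $\B\times\{|y_j|\le R\}$. Then it stays within $2\gamma$ on a ball of
radius $\gamma/C$, so $\mathrm{vol}(\lambda)\ge C^{-1}\gamma^{2(n+r)}$. This event
therefore has probability at most $k^C\gamma^2$. The number of small charts is
bounded by a power of $k$. Hence, if $\gamma$ is a suitable fixed negative power
of $k$, there is a parameter $\lambda$ such that
\begin{equation}\label{avoid}
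\mathrm{dist}(\mathrm{j}_\lambda(x,y),\mathcal{S})\ge\gamma
\end{equation}
on $\B\times\{|y_j|\le R\}$ in every small chart. In particular $\lambda$ is
regular.
\smallskip

{\bf Step 3.} We deduce \eqref{vertical}. Consider the pairs $(\mathrm{j},D)$,
where $\mathrm{j}\in\J_0$ lies in a fixed closed ball containing all the values
of the maps $\mathrm{j}_\lambda$, and $D$ is tangent with $\|D\|=1$. They form a
compact semialgebraic set which does not depend on $k$. On this set
$\|a\|\,\mathrm{dist}(\mathrm{j},\mathcal{S})$ vanishes wherever $\|\pi_*D\|$
does. By \L ojasiewicz's inequality and \eqref{avoid},
\begin{equation}\label{loj}
(\gamma\|a\|)^\theta\le C\,\|\pi_*D\|\qquad
\text{for }D\in\D X_\lambda,\ \|D\|=1,
\end{equation}
with $\theta$ independent of $k$.

In a small chart, $\psi=\sum\chi_j(x)|y_j|^2$, where the functions $\chi_j$ are
bounded below and have bounded derivatives. Apply \eqref{leibniz} to each term,
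with $f=y_j$. Here $\|\pi_*D'\|\le C(\|a\|+\|\pi_*D\|)$. We also have
$\|D\|^2\le C(\|a\|^2+\|\pi_*D\|^2+\sum|Dy_j|^2)$. So there is a constant $C_1$
such that
$$B_\psi(D)\ge 2C_1^{-1}\|D\|^2-C_1\bigl(\|a\|^2+\|\pi_*D\|^2\bigr).$$
Let $\|D\|=1$. Either $C_1\|a\|^2\le C_1^{-1}$, or else \eqref{loj} gives
$\|\pi_*D\|\ge C^{-1}\gamma^\theta$. In both cases
$$B_\psi(D)\ge C_1^{-1}-C\gamma^{-2\theta}\|\pi_*D\|^2.$$
Finally we use \eqref{norms}. Since $\gamma$ and $\mu$ are fixed powers of $k$,
we obtain \eqref{vertical} for some $K$.
\end{proof}

\section{Potentials attached to the branch divisors}

In this section we fix an index $j$, and we drop it from $\rho_j$, $u_j$, $V_j$,
$\ell_j$ and $T_j$. For $D\in\D E$ with symbol $a$, the number $a(du,du)$ depends
only on $\pi_*D$.

\begin{prop}\label{gain}
Let $\beta>0$. There is a constant $C$, depending on $\beta$, with the following
property. For all large $k$ and every regular $\lambda$ with
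$|\lambda-\lambda^0|\le\delta$, there is a smooth real function $\phi_j$ on $E$
such that
\begin{equation}\label{gainineq}
B_{\phi_j}(D)\ \ge\ \rho^4|a(du,du)|^2-C\delta\,|\pi_*D|^2-C\delta^\beta\|D\|^2
\qquad\text{for all }D\in\D X_\lambda.
\end{equation}
\end{prop}

The point is that $\beta$ is arbitrary, so that the last error can be made
smaller than the margin provided by Proposition \ref{trans}. To achieve this we
use a potential with a very mild singularity along the branch divisor. Its
exponent is
$$b=\frac{2\beta+1}{\beta+1}\in(1,2),\qquad\text{so that}\qquad
2-b=\frac{1}{\beta+1},\quad b-1=\frac{\beta}{\beta+1}.$$

\subsection{A periodic model}

The meromorphic function $\tau(w)=T(1,p(w))$ on $\T$ has simple zeros. Let
$\Omega\subset\T$ be an open set containing these zeros, whose closure contains
no pole of $p$. Let $\kappa$ be a smooth real function, compactly supported in
$\Omega$ and equal to $1$ near the zeros. Put $g_0=\kappa|\tau|^b$ and
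$\Delta=\partial_w\partial_{\bar w}$.

\begin{lem}\label{model}
There are a smooth real function $g_1$ on $\T$ and an open neighborhood $O$ of
the zeros of $\tau$, with $\kappa=1$ near $\overline{O}$, such that
$$\Delta^2g_1>0\ \text{ on }\overline{O},\qquad
\Delta^2(g_0+g_1)>0\ \text{ on }\T-O.$$
\end{lem}

\begin{proof}
Near a zero $w_0$ of $\tau$, and for $w\ne w_0$, we have
$\Delta^2g_0=|(\tau^{b/2})''|^2$. This is asymptotic to a positive multiple of
$|w-w_0|^{b-4}$, which is not integrable because $b<2$. So if $O$ is a union of
small enough discs around the zeros, then $\int_{\T-O}\Delta^2g_0>0$, and
$\Delta^2g_0\ge 0$ on $\partial O$.

The function equal to $0$ on $\overline{O}$ and to $-\Delta^2g_0$ elsewhere is
then upper semicontinuous, and its integral is negative. It therefore lies
strictly below a smooth function $f$ with integral zero. We take for $g_1$ a
solution of $\Delta^2g_1=f$ on $\T$.
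\end{proof}

We fix a constant $\Theta>0$ such that the two quantities in Lemma \ref{model}
are at least $\Theta^{-1}$ on the indicated sets.

\subsection{Transplanting the model}

\begin{proof}[Proof of Proposition \ref{gain}]
Let $w=u/\delta:V\to\T$, and let $V'=w^{-1}(\Omega)$. By Lemma \ref{maps}, the
section $\sigma=(\ell Z_0)^{2^j}$ of $\Psi^*E_j$ has norm between $C^{-1}$ and
$C$ on $V'$. Define the holomorphic function $\eta=y_j/\sigma$ on
$\pi^{-1}(V')$. Since $|\lambda-\lambda^0|\le\delta$, we have
\begin{equation}\label{eta}
\eta^2=\tau(w)+h\qquad\text{on }X_\lambda\cap\pi^{-1}(V'),
\end{equation}
where $h$ is a holomorphic function on $V'$ with $|h|\le C\delta$.

If a point of $\mathrm{supp}\,\rho$ is mapped by $w$ into $\mathrm{supp}\,\kappa$,
then the ball of radius $\delta/C$ around it lies in $V'$. At such points Cauchy's
estimates give $|\nabla^ih|\le C\delta^{1-i}$ for $i\le 4$, in the fixed metric of
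$M$.

For $\zeta\in\C$, consider the function
$$\phi^\zeta=\Theta\,\delta^4\rho^4\,
\bigl(g_1(w)+\kappa(w)\,|\eta-\zeta|^{2b}\bigr),$$
extended by zero to $E$. It is smooth away from $\{\eta=\zeta\}$. We first show
that, if $|\zeta|$ is less than some $\zeta_0>0$ depending on $k$ and $\lambda$,
then $\phi^\zeta$ satisfies \eqref{gainineq} at all points $z\in X_\lambda$ away
from $\{\eta=\zeta\}$. We may assume that $\pi(z)\in\mathrm{supp}\,\rho$.

The basic computation is the following. Let $g$ be a function on a part of $\T$
where its derivatives up to order $4$ are bounded. Each derivative falling on
$g(w)$ produces a factor $\delta^{-1}$. Therefore
\begin{equation}\label{osc}
B_{\delta^4\rho^4g(w)}(D)=\rho^4\,(\Delta^2g)(w)\,|a(du,du)|^2
+O(\delta)\,|\pi_*D|^2.
\end{equation}
\smallskip

{\bf Step 1.} Suppose that $w\notin O$ at $\pi(z)$, and take $\zeta=0$. Since
$D\in\D_zX_\lambda$, only the restriction of $\phi^0$ to $X_\lambda$ matters. By
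\eqref{eta}, this restriction is the pullback of the function
$$\Theta\,\delta^4\rho^4\,(g_0+g_1)(w)+\Theta\,\delta^4\rho^4\,\kappa(w)\,
\bigl(|\tau(w)+h|^b-|\tau(w)|^b\bigr)$$
on $M$. The function $|\tau|$ is bounded below on $\Omega-O$. So the bounds on $h$
show that the derivatives of the second term up to order $4$ are $O(\delta)$ at
$\pi(z)$. Applying \eqref{osc} and Lemma \ref{model} to the first term, we obtain
\begin{equation}\label{smoothcase}
B_{\phi^0}(D)\ge\rho^4|a(du,du)|^2-C\delta\,|\pi_*D|^2.
\end{equation}
\smallskip

{\bf Step 2.} Suppose that $w\in O$ and $|\eta|\ge\delta^{(\beta+1)/2}$ at $z$,
and again take $\zeta=0$. Here $\kappa=1$. By \eqref{osc} and Lemma \ref{model},
the term of $\phi^0$ containing $g_1$ contributes at least the right-hand side of
\eqref{smoothcase}.

On $X_\lambda$, the other term is the pullback of $\Theta\delta^4\rho^4|f|^2$,
where $f$ is a local branch of $(\tau(w)+h)^{b/2}$ on $M$. We have $|f|\le C$ and
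$$|df|\le C\,|\eta|^{b-2}\,\delta^{-1}\le C\,\delta^{-3/2}.$$
We apply Lemma \ref{product} on $M$ to the operator $\pi_*D$. It shows that this
term contributes at least $-C\delta^4\delta^{-3}|\pi_*D|^2$. So
\eqref{smoothcase} holds in this case too.

The points treated in Steps 1 and 2 form a compact subset of $X_\lambda$, near
which $\phi^\zeta$ converges smoothly to $\phi^0$ as $\zeta\to 0$. We choose
$\zeta_0\le\delta^{(\beta+1)/2}$ so small that
$|B_{\phi^\zeta}(D)-B_{\phi^0}(D)|\le\delta^\beta\|D\|^2$ at these points whenever
$|\zeta|\le\zeta_0$. This gives \eqref{gainineq} there.
\smallskip

{\bf Step 3.} Suppose that $w\in O$ and $|\eta|<\delta^{(\beta+1)/2}$ at $z$. Let
$|\zeta|\le\zeta_0$, with $\eta(z)\ne\zeta$. The term containing $g_1$ is treated
as in Step 2. The other term is $\Theta\delta^4\rho^4|f|^2$, where $f$ is now a
local branch of $(\eta-\zeta)^b$ on $E$.

Since $\mu/\delta\to 0$, a small chart containing $\pi(z)$ lies over $V'$. In this
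chart $\eta$ is the product of the coordinate $y_j$ with a bounded holomorphic
function on $3\B$, so $\|d\eta\|\le C$. Hence
$$|f|+\|df\|\le C\,|\eta-\zeta|^{b-1}\le C\,\delta^{\beta/2}.$$
The operator $D'$ of Lemma \ref{product} thus satisfies
$|\pi_*D'|\le C\delta^{\beta/2}\|D\|$, by \eqref{norms}. So this term contributes
at least $-C\delta^\beta\|D\|^2$, and \eqref{gainineq} holds at $z$.
\smallskip

{\bf Step 4.} We define $\phi_j$ as the average of $\phi^\zeta$ with respect to a
smooth probability density supported in $\{|\zeta|<\zeta_0\}$. This replaces
$|\eta|^{2b}$ by its convolution with a smooth function, so $\phi_j$ is smooth on
$E$.

Since $2b>2$, the distributional derivatives of $|\eta|^{2b}$ on $\C$ up to order
$4$ are locally integrable functions, equal to the classical ones away from $0$.
Therefore, at every point, $B_{\phi_j}(D)$ is the average of the numbers
$B_{\phi^\zeta}(D)$, which are defined for all but at most one value of $\zeta$.
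Each of them satisfies \eqref{gainineq}, and so does their average.
\end{proof}

\section{From towers to complete intersections}

We can now put the two estimates together. It then remains to remove the
auxiliary variables $y_j$, and this is where the doubling of the degrees in
\eqref{degrees} is used.

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1.} Let $K$ be the constant of Proposition \ref{trans}, and put
$\beta=K+2$. For large $k$, let $\lambda$ be given by Proposition \ref{trans}, and
let $\phi_1,\dots,\phi_r$ be given by Proposition \ref{gain}. With $A$ as in
\eqref{base}, define on $E$
$$\phi=\delta^{K+1}\psi+A\sum_{j=1}^r\phi_j,\qquad
\alpha=\pi^*\omega+i\partial\dbar\phi.$$
We add \eqref{base}, applied to $\pi_*D$, to the corresponding multiples of
\eqref{vertical} and \eqref{gainineq}. For all $D\in\D X_\lambda$ this gives
$$B_\alpha(D)\ \ge\ (C^{-1}-C\delta)\,|\pi_*D|^2
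+(C^{-1}\delta^{K+1}-C\delta^{K+2})\,\|D\|^2.$$
So $B_\alpha$ is positive definite on $\D X_\lambda$ once $k$ is large. We fix such
a $k$.
\smallskip

{\bf Step 2.} For $\varepsilon\in\C$, let $X^\varepsilon\subset E$ be defined by
the equations
\begin{gather}
s=\varepsilon y_1,\qquad y_j^2-t_j=\varepsilon y_{j+1}\quad(1\le j\le r-1),
\label{graph}\\
y_r^2=t_r,\qquad F_1=\dots=F_{c-1}=0.\label{rest}
\end{gather}
They make sense by \eqref{degrees}, and $X^0=X_\lambda$. For $|\varepsilon|\le 1$
all the $X^\varepsilon$ lie in a fixed compact subset of $E$: the equation
$y_r^2=t_r$ bounds $y_r$, and then \eqref{graph} bounds $y_{r-1},\dots,y_1$ in
turn.

Since $\lambda$ is regular, these equations have independent differentials along
$X^\varepsilon$ for small $\varepsilon$. Moreover, the conditions \eqref{tangent}
are closed in $(\varepsilon,z,D)$. By compactness, $B_\alpha$ is positive definite
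on $\D X^\varepsilon$ for small $\varepsilon$. We fix such an $\varepsilon\ne 0$.
\smallskip

{\bf Step 3.} The equations \eqref{graph} can now be solved successively for
$y_1,\dots,y_r$. They cut out transversely the image of a holomorphic section
$\Gamma:M\to E$. The pullbacks by $\Gamma$ of the $c$ equations \eqref{rest} are
sections of $L^{\otimes 2^{r+1}k}$. Their differentials are independent along their
common zero set $X=\Gamma^{-1}(X^\varepsilon)$, which is nonempty because $L$ is
ample and $c<n$. So $X$ is a complete intersection of dimension $d$, and $\Gamma$
maps it isomorphically onto $X^\varepsilon$.

Put $\varphi=\phi\circ\Gamma$. Then
$\Gamma^*\alpha=\omega+i\partial\dbar\varphi$, and $B_{\Gamma^*\alpha}$ is positive
definite on $\D X$. As in Step 2, this remains true when the $c$ sections are
slightly perturbed. Lemma \ref{crit} now gives the theorem. The integer $m$ is
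$2^{r+1}$ times the exponent used to make $L$ very ample.
\end{proof}

In projective space the range of dimensions cannot be enlarged, and we obtain a
complete answer to the question asked in the Introduction.

\begin{cor}
For $1\le d<n$, the following conditions are equivalent:

$(a)$ $n\ge 2d$;

$(b)$ some $d$-dimensional complete intersection in $\CP^n$ carries a K\"ahler
metric with negative Calabi operator;

$(c)$ some $d$-dimensional closed complex submanifold of $\CP^n$ carries a
Hermitian metric of negative holomorphic bisectional curvature.
\end{cor}

\begin{proof}
Theorem \ref{main} shows that $(a)$ implies $(b)$, and $(b)$ implies $(c)$. If $X$
is as in $(c)$, then its cotangent bundle is Griffiths positive, hence ample. So
$H^0(X,S^e\Omega_X)\ne 0$ for large $e$. By Schneider's theorem \cite{Sch}, these
spaces vanish for all $e\ge 1$ when $X\subset\CP^n$ is smooth of dimension
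$d>n/2$. Therefore $n\ge 2d$.
\end{proof}

\begin{rem}
The equation $s$ is the only one among $s,F_1,\dots,F_{c-1}$ which does not involve
the variables $y_j$. It must have this form for \eqref{graph} to be solvable, and
this is why $c-1$ rather than $c$ appears in \eqref{count}. With this loss, the
count \eqref{count} succeeds exactly in the range allowed by Schneider's theorem.
\end{rem}

\begin{rem}
The change of metric is essential. By the Gauss equation, the Calabi form of the
metric induced on $X\subset\CP^n$ takes a positive value on every nonzero tensor
in the kernel of the second fundamental form $S^2TX\to N_X$. This kernel is
nonzero at every point when $c<d(d+1)/2$.
\end{rem}

For $d\ge 2$ the Lefschetz theorem shows that our submanifolds have the same
fundamental group as $M$, so those in $\CP^n$ are simply connected. Theorem
\ref{main} has two limitations. The degrees are multiples of a large fixed integer,
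which comes from the height of the tower. Also, the equations form an open set in
the usual topology, near a very special degeneration, and we make no claim about a
general complete intersection. It would be interesting to know whether every
sufficiently large multidegree occurs.

\begin{thebibliography}{99}

\bibitem{AG} M. Ancona, D. Gayet, {\em On the curvatures of random complex
submanifolds}, arXiv:2412.02486.

\bibitem{A1} D. Auroux, {\em Symplectic maps to projective spaces and symplectic
invariants}, Turkish J. Math. {\bf 25} (2001), 1--42.

\bibitem{A2} D. Auroux, {\em Estimated transversality in symplectic geometry and
projective maps}, Symplectic geometry and mirror symmetry (Seoul, 2000), World
Scientific, 2001, 1--30.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\em Real algebraic geometry},
Springer, 1998.

\bibitem{BD} D. Brotbek, L. Darondeau, {\em Complete intersection varieties with
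ample cotangent bundles}, Invent. Math. {\bf 212} (2018), 913--940.

\bibitem{CV} E. Calabi, E. Vesentini, {\em On compact, locally symmetric K\"ahler
manifolds}, Ann. of Math. {\bf 71} (1960), 472--507.

\bibitem{De} O. Debarre, {\em Varieties with ample cotangent bundle}, Compos. Math.
{\bf 141} (2005), 1445--1459.

\bibitem{Do} S. K. Donaldson, {\em Symplectic submanifolds and almost-complex
geometry}, J. Differential Geom. {\bf 44} (1996), 666--705.

\bibitem{DX} Y.-H. Du, S.-Y. Xie, {\em Ample vector bundles without
Griffiths-semipositive metrics}, arXiv:2609.26504.

\bibitem{Mi} J. Milnor, {\em On Latt\`es maps}, Dynamics on the Riemann sphere,
Eur. Math. Soc., 2006, 9--43.

\bibitem{Mo} J.-P. Mohsen, {\em Construction of negatively curved complete
intersections}, Duke Math. J. {\bf 171} (2022); arXiv:1805.10411.

\bibitem{Mori} S. Mori, {\em On a generalization of complete intersections},
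J. Math. Kyoto Univ. {\bf 15} (1975), 619--646.

\bibitem{MS} G. D. Mostow, Y.-T. Siu, {\em A compact K\"ahler surface of negative
curvature not covered by the ball}, Ann. of Math. {\bf 112} (1980), 321--360.

\bibitem{Na} J. Nash, {\em $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60}
(1954), 383--396.

\bibitem{OA} OpenAI, {\em Ample rank-two bundles on the quadric surface without
Griffiths-positive metrics}, preprint, 2026, github.com/openai/math.

\bibitem{Sch} M. Schneider, {\em Symmetric differential forms as embedding
obstructions and vanishing theorems}, J. Algebraic Geom. {\bf 1} (1992), 175--181.

\bibitem{Wo} R. Wongkew, {\em Volumes of tubular neighbourhoods of real algebraic
varieties}, Pacific J. Math. {\bf 159} (1993), 177--184.

\bibitem{Xie} S.-Y. Xie, {\em On the ampleness of the cotangent bundles of complete
intersections}, Invent. Math. {\bf 212} (2018), 941--996.

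\bibitem{Zh} F. Zheng, {\em Examples of non-positively curved K\"ahler manifolds},
Comm. Anal. Geom. {\bf 4} (1996), 129--160.

\end{thebibliography}
\end{document}
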